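# Hyperbolic subgroups of $\mathrm{SL}(3,\mathbb R)$ beyond surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct discrete subgroups of $\mathrm{SL}(3,\mathbb R)$ which are word-hyperbolic and one-ended but are not virtually surface groups. They come from complexes in which surfaces meet in threes along closed curves. They are undistorted and Zariski dense, and they occur as thin subgroups in infinitely many commensurability classes of cocompact lattices. None of these groups has an Anosov representation into $\mathrm{SL}(3,\mathbb R)$. For one of them, given by four generators, the discrete and faithful representations nevertheless contain a non-empty open subset of the representation space.

*2020 Mathematics Subject Classification.* 22E40, 20F67, 57M07.

## 1 Introduction

Which groups can be realized as discrete subgroups of a given Lie group, and in which ways? For $\mathrm{PSL}(2,\mathbb C)$ a large part of the answer is the density theorem: every finitely generated Kleinian group is an algebraic limit of geometrically finite ones [NS12, Ohs11]. In higher rank the role of convex cocompact groups is played by Anosov representations, and the first case to consider is $\mathrm{SL}(3,\mathbb R)\cong\mathrm{PGL}(3,\mathbb R)$.

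Lee, Lee and Stecker [LLS] determined the Anosov representations of compact hyperbolic triangle reflection groups into this group. They asked whether every discrete and faithful representation of a triangle group is a limit of Anosov ones. Behind their question lies a more basic one: does Anosov theory account for the hyperbolic subgroups of $\mathrm{SL}(3,\mathbb R)$?

**Question 1.1.** *Let $\Gamma$ be a one-ended word-hyperbolic group. Is every discrete, faithful and Zariski dense representation $\Gamma\to\mathrm{SL}(3,\mathbb R)$ a limit of Anosov representations?*

We show that the answer is no, even for subgroups of cocompact lattices and for open sets of representations. Our groups are not Fuchsian, so the original question about triangle groups is not settled here.

### 1.1 Anosov representations and earlier work

Let $|\cdot|$ be a word length on a finitely generated group $\Gamma$. A representation $\rho\colon\Gamma\to\mathrm{SL}(3,\mathbb R)$ is *undistorted* if $\log\|\rho(\gamma)\|\ge c|\gamma|-C$ for some $c,C>0$. It then has finite kernel and discrete image. It is *Anosov* if the logarithm of the ratio of the two largest singular values of $\rho(\gamma)$ satisfies such a bound [Lab06, GW12, BPS19]. Very few groups have Anosov representations in this dimension.

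**Fact 1.2** (Canary–Tsouvalas [CT20, Theorem 1.1]). *A torsion-free hyperbolic group with an Anosov representation into $\mathrm{SL}(3,\mathbb R)$ is free or a closed surface group.*

Several non-Anosov discrete subgroups of $\mathrm{SL}(3,\mathbb R)$ are known. Barbot [Bar10] twists a reducible Fuchsian representation of a surface group by a character. The result stays discrete and faithful, but it ceases to be Anosov when the stable norm of the character reaches a threshold. Carvajales, Lessa and Potrie [CLP24] found undistorted Zariski dense free groups which are not limits of Anosov representations. Tsouvalas [Tso26] found open sets of such representations for virtually free groups. There are also non-hyperbolic examples, such as $\mathbb Z^2*\mathbb Z$ and infinitely generated groups with full limit set; see [DH24]. Inside lattices, thin surface subgroups were constructed in [LRT11, LR16].

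Each hyperbolic group in this list is virtually free or virtually a surface group. To our knowledge, no other hyperbolic group was known to be discrete in $\mathrm{SL}(3,\mathbb R)$.

### 1.2 Results

A *book* is a connected complex $Y$ made of finitely many circles, the *bindings*, and finitely many compact connected surfaces, the *pages*. Each page has negative Euler characteristic and non-empty boundary, and each of its boundary circles is attached to a binding by a homeomorphism. The *valence* of a binding is the number of boundary circles attached to it.

Such complexes are also called surface amalgams [Laf07]. If the pages are orientable, $Y$ thickens to a hyperbolizable 3-manifold, a book of $I$-bundles [CS94]. We call $Y$ *balanced* if its pages and bindings can be oriented so that exactly half of the attaching maps of each page preserve orientation.

Our main theorem is the following.

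**Theorem 1.3.** *Let $Y$ be a book in which every binding has valence two or three. Then a finite index subgroup $\Gamma$ of $\pi_1(Y)$ has a faithful, undistorted and Zariski dense representation into $\mathrm{SL}(3,\mathbb R)$. If $Y$ is balanced, one can take $\Gamma=\pi_1(Y)$.*

*If some binding has valence three, then $\Gamma$ is one-ended, hyperbolic and not virtually a surface group. In that case no finite index subgroup of $\Gamma$ has an Anosov representation into $\mathrm{SL}(3,\mathbb R)$.*

A simple balanced example consists of three copies of a twice-holed torus, glued by the identity along the boundary.

The construction can be carried out inside lattices. Let $K\subset\mathbb R$ be a totally real number field, and let $L=K(\sqrt m)\subset\mathbb R$ be a quadratic extension, where $m\in K$ is positive and is negative at all other places of $K$. Let $h$ be a non-degenerate Hermitian form on $L^3$ which is definite at those other places. Then $\mathrm{SU}(h,\mathcal O_L)$ is a lattice in $\mathrm{SL}(3,\mathbb R)$, and it is cocompact if $K\ne\mathbb Q$ [Mor15, Chapter 6]. A lattice is *of Hermitian type* if it is commensurable with a conjugate of such a group.

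**Theorem 1.4.** *Every lattice of Hermitian type in $\mathrm{SL}(3,\mathbb R)$ contains an undistorted, Zariski dense subgroup of infinite index which is the fundamental group of a book with all valences equal to three.*

**Corollary 1.5.** *Every lattice of Hermitian type in $\mathrm{SL}(3,\mathbb R)$ contains an undistorted subgroup $\pi_1(S)*\mathbb Z$, where $S$ is a closed hyperbolic surface.*

Our last result concerns a group whose characters, like those of a triangle group, locally depend on a single parameter. Let
$$W=\left\langle s_1,s_2,s_3,g \;\middle|\; \begin{array}{l} s_1^2=s_2^2=s_3^2=(s_1s_2)^3=(s_1s_3)^2=(s_3gs_3g^{-1})^3=1,\\ gs_1=s_1g,\quad gs_2=s_2g\end{array}\right\rangle .$$

**Theorem 1.6.** *The group $W$ is one-ended and hyperbolic, and none of its finite index subgroups has an Anosov representation into $\mathrm{SL}(3,\mathbb R)$. It has pairwise non-conjugate representations $\rho_\ell$, for $0<\ell<\frac1{20}$, which are faithful, undistorted and Zariski dense. Their conjugates form an open subset of $\mathrm{Hom}(W,\mathrm{SL}(3,\mathbb R))$.*

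Kassel and Potrie asked whether a non-rigid representation which stays discrete, or undistorted, under small deformations must be Anosov. Counterexamples were known in higher dimensions, and in dimension three for virtually free groups; see [Tso24, Tso26]. Theorem 1.6 gives one for a one-ended group in dimension three. The idea of using a finite subgroup to keep an element singular under deformation is taken from [Tso26].

The construction starts from Barbot's representations at the threshold where they stop being Anosov. We arrange that on each page this happens along the boundary. A binding then acts as a *homology*, that is, a diagonalizable matrix with a double eigenvalue. Its centralizer contains a circle of rotations, and we use these rotations to place the pages at angles of $120^\circ$. Nested cones, in the spirit of the nested boxes of [LLS], then show that no cancellation occurs in long products.

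**Remark 1.7.** In contrast with the limits of Anosov representations studied in [LLS], our representations have no continuous boundary map (Proposition 4.4). They contain homologies, so they do not answer the question of Douba and Tsouvalas about regular subgroups [DT23]. The method does not apply to $\mathrm{SL}(3,\mathbb Z)$, which contains no homology of infinite order.

**Remark 1.8.** The number three is intrinsic to the method. Placing $k$ pages requires vectors $u_j\in\mathbb R^2$ and linear forms $\xi_j$ with $\xi_j(u_j)>0>\xi_j(u_i)$ for $i\neq j$. Suppose $k\ge4$. Applying $\xi_4$ to a linear relation between $u_1,u_2,u_3$ shows that one of them is a non-negative combination of the other two, which is impossible. We do not know whether a book with a binding of valence four can have a discrete and faithful representation into $\mathrm{SL}(3,\mathbb R)$.

### 1.3 Overview

Section 2 puts suitable hyperbolic metrics on books. Section 3 proves a lower bound for the norms of certain matrix products. In Section 4 we turn this bound into a criterion for a representation to be undistorted and Zariski dense. Sections 5, 6 and 7 apply the criterion to prove Theorems 1.3, 1.4 and 1.6.

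## 2 Books of surfaces

### 2.1 Trees of pages

**Definition 2.1.** Let $P\subset\mathbb H^2$ be a closed convex set bounded by at least three complete geodesics, at mutual distances at least $8$. Let $f\colon P\to\mathbb R$ be $1$-Lipschitz. We call $(P,f)$ a *wide page* if

1. $f$ maps each boundary geodesic isometrically onto $\mathbb R$, and
2. $f$ is constant on each segment of length $4$ which leaves $\partial P$ perpendicularly.

If $q,q'$ are the endpoints of the common perpendicular of two boundary geodesics, and $d$ is its length, then
$$d\ge8,\qquad |f(q')-f(q)|\le d-8. \tag{2.1}$$

**Definition 2.2.** A *tree of pages* is a space $X$ with a function $f\colon X\to\mathbb R$, obtained by gluing wide pages along their boundary geodesics compatibly with $f$. The resulting lines are its *bindings*. We require that each binding lies on two or three pages, and that the incidence graph of pages and bindings is a tree.

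An action of a group $\Gamma$ on $X$ is *admissible* if it is proper, cocompact and isometric, permutes the pages, and $f\circ\gamma-f$ is a constant $\varphi(\gamma)$ for every $\gamma\in\Gamma$.

With its path metric, $X$ is a proper $\mathrm{CAT}(-1)$ space by the gluing theorem [BH99, Chapter II.11]. So a group acting admissibly is quasi-isometric to $X$ and is hyperbolic. The stabilizer of a page acts cocompactly on that page, and hence induces a non-elementary discrete group of isometries of $\mathbb H^2$.

**Lemma 2.3.** *Let $\Gamma$ be virtually torsion-free and act admissibly on $X$. Suppose that some binding lies on three pages. Then $\Gamma$ is one-ended and not virtually a surface group, and none of its finite index subgroups has an Anosov representation into $\mathrm{SL}(3,\mathbb R)$.*

*Proof.* Call a connected union of pages a *plane* if it contains exactly two pages at each of its bindings. A plane is convex in $X$ and isometric to $\mathbb H^2$. Any two pages lie in a common plane, since a geodesic in the incidence tree uses at most two pages at each binding.

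The ideal circles of the planes through a fixed page therefore have a connected union which contains the endpoints of all bindings. These endpoints form a non-empty $\Gamma$-invariant set, which is dense in $\partial X$. So $\partial X$ is connected and $\Gamma$ is one-ended.

Along a binding with three pages, $X$ contains three half-planes with a common boundary line. Thus $\partial X$ contains a theta graph and is not a circle. Hence $\Gamma$ is not virtually a surface group. The last claim follows from Fact 1.2, since the Anosov property passes to finite index subgroups. ∎

### 2.2 Balanced books

**Lemma 2.4.** *Every book has a balanced finite cover.*

*Proof.* Let $Q$ be a page. Attach to each boundary circle a disk with a cone point of order $4$. Since $Q$ has at most $|\chi(Q)|+2$ boundary circles, the resulting closed orbifold has negative Euler characteristic. It is therefore finitely covered by a closed orientable hyperbolic surface.

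Pass to a connected double cover of this surface and remove the preimages of the disks. We obtain an orientable cover $Q'\to Q$ whose boundary circles all cover with degree $4$. The deck involution of the double cover preserves orientation and groups these circles into pairs.

Take several copies of each $Q'$, so that all pages are covered with the same total degree $8k$. Over each binding take $2k$ circles covering it with degree $4$. Orient $k$ of them in one direction of the binding and $k$ in the other.

Above each boundary circle of a page of $Y$ there are $k$ pairs of circles. Attach them bijectively to the $2k$ new bindings, compatibly with the projections, so that the two members of a pair go to bindings of opposite directions. Exactly one attaching map in each pair preserves orientation. Hence each component of the resulting cover is balanced. ∎

Let $Q$ be a compact hyperbolic surface whose boundary circles are geodesics of length $\ell$, and let $f\colon Q\to\mathbb R/\ell\mathbb Z$ be a map. We call $(Q,f)$ *wide* if the universal cover of $Q$, with a lift of $f$, is a wide page.

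**Lemma 2.5.** *Let $Q$ be a page of a balanced book, with its boundary circles oriented like the bindings. For all small $\ell$ there is a wide structure $(Q,f)$ with boundary lengths $\ell$ such that $f$ preserves the orientation of each boundary circle.*

*Proof.* Fix a pants decomposition of $Q$, and fix the lengths and twists of its interior curves. Give the boundary circles length $\ell$. Define $r_\ell$ by $\ell\cosh r_\ell=1$, so that $r_\ell\ge4$ for small $\ell$. By the collar lemma [Bus92, Chapter 4], the collars of width $r_\ell$ around the boundary circles are embedded and disjoint.

Let $Q_\ell$ be the closure of their complement. Its boundary circles have length $1$. As $\ell\to0$, the right-angled hexagons which make up the pants converge. Hence $Q_\ell$ converges smoothly to a cusped hyperbolic surface $Q_0$ truncated along horocycles of length $1$. In particular, there are uniformly Lipschitz diffeomorphisms $Q_\ell\to Q_0$ which are isometric on the boundary.

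Map each boundary circle of $Q_0$ onto $\mathbb R/\mathbb Z$ by an orientation-preserving isometry. Since the book is balanced, the degrees of these maps sum to zero with respect to the boundary orientation. So they extend to a smooth map $Q_0\to\mathbb R/\mathbb Z$.

Composing and multiplying by $\ell$ gives a map $f\colon Q_\ell\to\mathbb R/\ell\mathbb Z$ with Lipschitz constant $O(\ell)$. Extend it over the collars by making it constant on the perpendiculars to $\partial Q$. On each collar it is then the nearest point projection followed by an isometry onto $\mathbb R/\ell\mathbb Z$. For small $\ell$ it is $1$-Lipschitz everywhere. ∎

If wide surfaces with the same $\ell$ are glued along their boundaries using $f$, with valences two or three, then the universal cover of the resulting book is a tree of pages. The action of the fundamental group on it is admissible.

## 3 Nested cones

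We use coordinates $(x,y,z)$ on $\mathbb R^3$, with standard basis $e_1,e_2,e_3$. For $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $\pm1$ and $\psi\in\mathbb R$, put
$$[A,\psi]=\begin{pmatrix}a&0&b\\0&e^{\psi/2}&0\\c&0&d\end{pmatrix}.$$
Then $[A,\psi][A',\psi']=[AA',\psi+\psi']$. Let $D(t)=\operatorname{diag}(e^{t/2},e^{-t/2})$ and
$$H(t)=[D(t),t],\qquad \sigma=[-1,0],\qquad R=\begin{pmatrix}-\frac12&-\frac{\sqrt3}2&0\\ \frac{\sqrt3}2&-\frac12&0\\0&0&1\end{pmatrix}.$$
The homologies $H(t)=\operatorname{diag}(e^{t/2},e^{t/2},e^{-t/2})$ commute with the rotation $R$. The involution $\sigma$ commutes with every $[A,\psi]$, and $\sigma R\sigma=R^{-1}$.

For $G\in\mathrm{GL}(3,\mathbb R)$ let $N(G)=\|G\|\,|\det G|^{-1/3}$. This is the operator norm of the element of $\mathrm{SL}(3,\mathbb R)$ with the same image in $\mathrm{PGL}(3,\mathbb R)$. We identify these two groups throughout.

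**Definition 3.1.** A *crossing matrix of length $d\ge8$* is a matrix $[A,\psi]$ with $\psi\le d-8$ and
$$A=\pm\begin{pmatrix}\cosh\frac d2&-\sinh\frac d2\\ \sinh\frac d2&-\cosh\frac d2\end{pmatrix}\quad\text{or}\quad A=\pm\begin{pmatrix}\sinh\frac d2&-\cosh\frac d2\\ \cosh\frac d2&-\sinh\frac d2\end{pmatrix}.$$

Put $\tau=\tan\frac\pi{12}=2-\sqrt3$, and consider the cones
$$\mathcal C^+=\{xz\ge0,\ |y|\le\tau|x|\},\qquad \mathcal C^-=\{xz\le0,\ |y|\le\tau^{-1}|x|\}.$$
Both are preserved by all $H(t)$. We will use the estimate
$$\sinh\tfrac d2\ \ge\ e^{(d-8)/2}\sinh4\ \ge\ 27\,e^{(d-8)/2}\qquad(d\ge8). \tag{3.1}$$

**Lemma 3.2.** *Write $(x',y',z')$ for the image of $(x,y,z)$.*

1. *$R^{\pm1}$ maps $\mathcal C^+$ into $\mathcal C^-$, with $|x'|\ge\tau|x|$ and $z'=z$.*
2. *A crossing matrix of length $d$ maps $\mathcal C^-$ into $\mathcal C^+$, with $|x'|,|z'|\ge\sinh\frac d2\,(|x|+|z|)$.*

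*Proof.* (1) We have $x'=-\frac12x\mp\frac{\sqrt3}2y$ and $|y|\le\tau|x|$. Since $1-\sqrt3\,\tau=2\tau$, the sign of $x'$ is opposite to that of $x$, and $|x'|\ge\tau|x|$. The vector $(x,y)$ makes an angle of at most $\frac\pi{12}$ with the $x$-axis. So $(x',y')$ makes an angle of at most $\frac\pi3+\frac\pi{12}=\frac{5\pi}{12}$ with that axis, and $\tan\frac{5\pi}{12}=\tau^{-1}$.

(2) Since $x$ and $-z$ have the same sign, there is no cancellation in $x'$ or in $z'$. This gives $x'z'\ge0$ and the stated lower bounds. Finally $\tau^{-2}=7+4\sqrt3<27$, so (3.1) gives
$$|y'|\le e^{(d-8)/2}\tau^{-1}|x|\le\tau\sinh\tfrac d2\,|x|\le\tau|x'|. \qquad ∎$$

**Proposition 3.3.** *Let $n\ge0$ and $t_0,\dots,t_n\in\mathbb R$. For $1\le i\le n$, let $M_i$ be a crossing matrix of length $d_i$ and let $\epsilon_i=\pm1$. Then*
$$G=H(t_0)\cdot M_1H(t_1)R^{\epsilon_1}\cdots M_nH(t_n)R^{\epsilon_n}$$
*satisfies*
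$$N(G)\ge\tfrac1{\sqrt2}\exp\tfrac16\Big(\sum_{i=1}^nd_i+\sum_{i=0}^n|t_i|\Big).$$

*Proof.* For $v=(x,y,z)$ let $\mu(v)=\min(|x|,|z|)$. Write $M_i=[A_i,\psi_i]$ and $G_i=M_iH(t_i)R^{\epsilon_i}$.

Let $v\in\mathcal C^+$. By Lemma 3.2(1), the vector $H(t_i)R^{\epsilon_i}v$ lies in $\mathcal C^-$, and one of its $x$- and $z$-coordinates has modulus at least $\tau e^{|t_i|/2}\mu(v)$. By Lemma 3.2(2), we get $G_iv\in\mathcal C^+$ and
$$\mu(G_iv)\ge\tau\sinh\tfrac{d_i}2\;e^{|t_i|/2}\mu(v).$$
We have $|\det G_i|=e^{(\psi_i+t_i)/2}$ and $\psi_i\le d_i-8$. Using (3.1) and $27\tau>e^{4/3}$, we obtain
$$|\det G_i|^{-1/3}\mu(G_iv)\ \ge\ 27\tau\,e^{(d_i-8)/3}e^{|t_i|/3}\mu(v)\ \ge\ e^{(d_i+|t_i|)/6}\mu(v).$$
Moreover, $|\det H(t_0)|^{-1/3}\|H(t_0)v\|\ge e^{|t_0|/3}\mu(v)$ for every $v$. Now apply the factors of $G$ successively to $(1,0,1)\in\mathcal C^+$, which has norm $\sqrt2$. ∎

## 4 Framed representations

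We identify $\mathbb H^2$ with the upper half-plane and its isometry group with $\mathrm{SL}^\pm(2,\mathbb R)/\{\pm1\}$. Let $\mathcal A$ be the imaginary axis, oriented from $0$ to $\infty$. For an isometry $E$, the symbol $[E,\psi]$ denotes a coset of $\langle\sigma\rangle$.

Let $(P,f)$ be a wide page and $q\in\partial P$. There is a unique isometry $E_q$ with the following properties:

- it sends $i$ to $q$;
- it sends $\mathcal A$ to the boundary geodesic through $q$, oriented so that $f$ increases;
- it sends the right side of $\mathcal A$ to the side containing $P$.

**Lemma 4.1.** *Let $q,q'\in\partial P$. Up to the sign $\sigma$, the matrix $[E_q,f(q)]^{-1}[E_{q'},f(q')]$ is*

1. *$H(t)$, if $q'$ lies on the same geodesic as $q$ and $t=f(q')-f(q)$;*
2. *a crossing matrix of length $d$, if $qq'$ is the common perpendicular of two boundary geodesics and has length $d$.*

*Proof.* In the first case $E_{q'}=E_qD(t)$.

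In the second case we may assume $E_q=1$. Then $qq'$ runs from $i$ to the right along the unit circle. The translation of length $d$ in this direction is
$$T=\begin{pmatrix}\cosh\frac d2&\sinh\frac d2\\ \sinh\frac d2&\cosh\frac d2\end{pmatrix}.$$
The page lies to the left of $T\mathcal A$. Depending on the orientation of this geodesic, $E_{q'}$ is therefore $T\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ or $T\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. These are the two matrices of Definition 3.1. The bounds on $d$ and $\psi$ are (2.1). ∎

**Definition 4.2.** Let $\Gamma$ act admissibly on a tree of pages $X$. A representation $\rho\colon\Gamma\to\mathrm{PGL}(3,\mathbb R)$ is *framed* if there are cosets $\Phi(q,P)\in\mathrm{PGL}(3,\mathbb R)/\langle\sigma\rangle$, for all pages $P$ and all $q\in\partial P$, such that

1. $\Phi(\gamma q,\gamma P)=\rho(\gamma)\Phi(q,P)$ for all $\gamma\in\Gamma$;
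2. for each page $P$, viewed as a subset of $\mathbb H^2$, there is $B_P\in\mathrm{PGL}(3,\mathbb R)$ with $\Phi(q,P)=B_P[E_q,f(q)]$ for all $q\in\partial P$;
3. $\Phi(q,P)^{-1}\Phi(q,P')=\langle\sigma\rangle R\langle\sigma\rangle$ whenever $P\ne P'$ both contain $q$.

The double coset in (3) consists of $R^{\pm1}$ and $R^{\pm1}\sigma$. If $\gamma$ preserves $P$ and acts on it by the isometry $\bar\gamma$, then $E_{\gamma q}=\bar\gamma E_q$. So (1) and (2) give
$$\rho(\gamma)\in B_P\,[\bar\gamma,\varphi(\gamma)]\,B_P^{-1}. \tag{4.1}$$

**Proposition 4.3.** *A framed representation is undistorted and Zariski dense.*

*Proof.* Fix a point $o$ on a binding $b_0$ and a page $P_0$ containing it. After conjugating $\rho$, we may assume $\Phi(o,P_0)=\langle\sigma\rangle$. For $\gamma\in\Gamma$, let
$$b_0,\ P_1,\ b_1,\ \dots,\ P_n,\ b_n=\gamma b_0$$
be the geodesic in the incidence tree. Let $d_i$ be the length of the common perpendicular of $b_{i-1}$ and $b_i$ in $P_i$. Join $o$ to $\gamma o$ by these perpendiculars and by segments of the bindings $b_0,\dots,b_n$. Let $t_0,\dots,t_n$ be the signed lengths of these segments. Then
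$$\operatorname{dist}(o,\gamma o)\le\sum d_i+\sum|t_i|.$$

Follow the frames along this path from $\Phi(o,P_0)$ to $\Phi(\gamma o,\gamma P_0)$. By Lemma 4.1, a perpendicular contributes a crossing matrix, and a segment of a binding contributes $H(t_i)$. For $0<i<n$, passing from $P_i$ to the different page $P_{i+1}$ contributes $R^{\pm1}$. All these factors are determined up to multiplication by $\sigma$.

We move the factors $\sigma$ to the right, which at most changes the signs of the exponents of $R$. Thus $\rho(\gamma)=UGU'$, where $G$ is as in Proposition 3.3 and $U,U'$ lie in the finite orthogonal group $\langle R,\sigma\rangle$. It follows that
$$N(\rho(\gamma))\ge\tfrac1{\sqrt2}\,e^{\operatorname{dist}(o,\gamma o)/6}.$$
Since the orbit map $\Gamma\to X$ is a quasi-isometry, $\rho$ is undistorted.

For Zariski density, let $G_0=\{[A,0]:A\in\mathrm{SL}(2,\mathbb R)\}$. The commutator subgroup of a non-elementary Fuchsian group is Zariski dense. So by (4.1), the Zariski closure of $\rho(\Gamma)$ contains
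$$B_PG_0B_P^{-1}=\Phi(q,P)\,G_0\,\Phi(q,P)^{-1}$$
for every page $P$. Using two pages at $o$, we see that it contains $G_0$ and $R^\epsilon G_0R^{-\epsilon}$ for some $\epsilon=\pm1$.

The vectors $e_1$ and $R^\epsilon e_1$ span the $xy$-plane. Hence the closure contains the elementary matrices in positions $(1,3)$ and $(2,3)$, as well as their transposes. These generate $\mathrm{SL}(3,\mathbb R)$. ∎

The following proposition is not needed for the main theorems. It shows how far framed representations are from being Anosov, even when $\Gamma$ is a surface group.

**Proposition 4.4.** *A framed representation admits no continuous equivariant map $\xi\colon\partial X\to\mathbb{RP}^2$.*

*Proof.* Suppose that $\xi$ exists. Let $P$ be a page, and let $\iota$ embed $\partial\mathbb H^2=\mathbb{RP}^1$ as the line $y=0$. Let $\gamma$ be an element of infinite order in the commutator subgroup of the stabilizer of $P$, with fixed points $\gamma_\pm$ at infinity. By (4.1), $\rho(\gamma)$ has an attracting fixed point, namely $B_P\iota(\gamma_+)$.

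Since $\rho$ is irreducible, there is $\eta\ne\gamma_-$ such that $\xi(\eta)$ is not on the repelling line of $\rho(\gamma)$. Iterating $\gamma$ gives $\xi(\gamma_+)=B_P\iota(\gamma_+)$. These points $\gamma_+$ are dense in the ideal boundary of $P$, so $\xi=B_P\iota$ there.

In particular, $\xi$ sends the forward endpoint of the binding through $q$ to $\Phi(q,P)[e_1]$, for every page $P$ containing $q$. Two different pages give different points, because $R^{\pm1}[e_1]\neq[e_1]$. This is a contradiction. ∎

## 5 Representations of books

Call a lift to $\mathrm{SL}(2,\mathbb R)$ of the holonomy of a compact orientable hyperbolic surface *positive* if all boundary elements have positive trace.

**Lemma 5.1.** *If the number of boundary circles is even and non-zero, a positive lift exists.*

*Proof.* Let $Q$ be the surface. Its fundamental group is free, so the holonomy has a lift. For any lift of the holonomy of a pair of pants, the product of the three boundary traces is negative; see [Gol09]. Multiply these products over a pants decomposition of $Q$. Each interior curve occurs twice, so the product of the boundary traces of $Q$ has sign $(-1)^{\chi(Q)}=1$.

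Thus an even number of boundary traces are negative. There is a character $\pi_1(Q)\to\{\pm1\}$ which equals $-1$ on exactly these boundary circles. Multiplying the lift by it gives a positive lift. ∎

**Proposition 5.2.** *Let $Y$ be a book with valences two or three, glued from wide orientable surfaces with boundary lengths $\ell$. Suppose that each page has a positive lift. Then $\pi_1(Y)$ has a framed representation.*

*Proof.* We construct a flat $\mathbb R^3$-bundle over $Y$. Write a page as $Q=\Lambda\backslash P$, where $\Lambda<\mathrm{SL}(2,\mathbb R)$ is the positive lift. Let $V_Q$ be the flat bundle $\Lambda\backslash(P\times\mathbb R^3)$, where $\gamma$ acts on $\mathbb R^3$ by $[\gamma,\varphi(\gamma)]$.

Along a boundary geodesic of $P$, choose lifts $E_q\in\mathrm{SL}^\pm(2,\mathbb R)$ which depend continuously on $q$. Let $\gamma$ be the generator of the stabilizer of this geodesic with $\varphi(\gamma)=\ell$. Then $\gamma=\pm E_qD(\ell)E_q^{-1}$, and the sign is $+$ because $\operatorname{tr}\gamma>0$. So $\gamma E_q=E_{\gamma q}$.

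The lifts can therefore be chosen $\Lambda$-equivariantly on all of $\partial P$. The columns of $[E_q,f(q)]$ then descend to a frame $e(q)$ of $V_Q$ along $\partial Q$. If $q'$ lies at signed distance $t$ from $q$ along the boundary, then under parallel transport
$$e(q')=e(q)H(t). \tag{5.1}$$

At each binding, label the attached boundary circles by $0,1$ or by $0,1,2$, and call their frames $e^{(j)}$. Identify the fibers over a point $q$ of the binding by the rule
$$e^{(j)}(q)=e^{(0)}(q)R^j. \tag{5.2}$$
Since $R$ commutes with $H(t)$, equation (5.1) shows that these identifications are parallel. So the bundles $V_Q$ glue to a flat bundle over $Y$. Let $\rho$ be its holonomy, viewed in $\mathrm{PGL}(3,\mathbb R)$.

Pull the bundle back to the universal cover $X$ and trivialize it by parallel transport. The frames become matrices $\Phi(q,P)$. They satisfy conditions (1) and (2) of Definition 4.2 by construction. Condition (3) follows from (5.2), because $R$ has order three. ∎

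*Proof of Theorem 1.3.* By Lemma 2.4 we may assume that $Y$ is balanced, since passing to a cover does not change the valences. Apply Lemma 2.5 to all pages with the same small $\ell$, and glue them using $f$. The gluing maps have the same orientations as the original ones, so the result is homeomorphic to $Y$.

Each page has an even number of boundary circles. Lemma 5.1 and Proposition 5.2 therefore give a framed representation of $\pi_1(Y)$. It is undistorted and Zariski dense by Proposition 4.3. Its kernel is finite, and hence trivial, since $Y$ is a finite aspherical complex. The second part of the theorem follows from Lemma 2.3. ∎

## 6 Thin subgroups of lattices

In a lattice we cannot shorten the bindings. We obtain wide pages from finite covers instead.

### 6.1 Wide pages in finite covers

We use Scott's theorem [Sco78] in its geometric form. Let $T\to S_0$ be a cover of a closed hyperbolic surface, with $\pi_1(T)$ finitely generated. Then every compact subset of $T$ embeds in some finite intermediate cover $S$, where $T\to S\to S_0$.

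Write $u(\zeta)=\log|\zeta|$ and $r(\zeta)=\operatorname{dist}(\zeta,\mathcal A)$ for $\zeta\in\mathbb H^2$. Then $|\nabla u|=1/\cosh r$.

**Lemma 6.1.** *Let $\Lambda<\mathrm{PSL}(2,\mathbb R)$ be a closed surface group containing $a=D(\ell)$, where $\ell>0$. There is a finite index subgroup $\Lambda_1$ containing $a$ with the following properties.*

1. *The collar $\langle a\rangle\backslash\{r\le4\}$ embeds in $S=\Lambda_1\backslash\mathbb H^2$.*
2. *There is a $1$-Lipschitz map $f\colon S\to\mathbb R/\ell\mathbb Z$ which equals $u$ on this collar.*

*Proof.* Choose $b\in\Lambda$ whose axis crosses $\mathcal A$, and let $U$ be the closed $2\ell$-neighborhood of this axis. Let $\beta\colon\mathbb H^2\to[0,\ell]$ be the function which is affine in the signed distance to the axis on $U$ and is constant on each side of $U$. We take it to be $0$ on the side of $0$ and $\ell$ on the side of $\infty$. It is $b$-invariant and $\frac14$-Lipschitz.

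The function $u$ is bounded on $U$. Hence the sum
$$u'(\zeta)=\sum_{k\ge0}\beta(a^{-k}\zeta)+\sum_{k<0}\big(\beta(a^{-k}\zeta)-\ell\big)$$
has only finitely many non-zero terms on the strip $\{0\le u\le\ell\}$. It satisfies $u'\circ a=u'+\ell$. It follows that $|u-u'|\le C$ on $\mathbb H^2$ for some $C>0$.

The intersection $U\cap a^kU$ is compact for $k\neq0$ and empty for large $|k|$. So there is $r_0\ge4$ such that the translates $a^kU$ are pairwise disjoint in $\{r>r_0\}$. On this set both $u$ and $u'$ are locally $\frac14$-Lipschitz.

Put $r_1=r_0+2C$. Let $\eta$ be the function of $r$ which is $1$ for $r\le r_0$, is $0$ for $r\ge r_1$, and is affine in between. Define
$$f=\eta u+(1-\eta)u'.$$
For $r\le r_0$ we have $f=u$. For $r>r_0$ we have $|\nabla f|\le\frac14+C\cdot\frac1{2C}<1$ almost everywhere. So $f$ is $1$-Lipschitz, and it descends to a map $\langle a\rangle\backslash\mathbb H^2\to\mathbb R/\ell\mathbb Z$.

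Next choose disjoint half-planes $B^\pm$, bounded by perpendiculars to the axis of $b$, such that $b^n$ maps the complement of $B^-$ onto the interior of $B^+$. For large $n$ we can take them to be arbitrarily small neighborhoods of the fixed points of $b$. We may thus assume that

- $B^\pm$ lie in $\{r>r_1\}$ and miss $a^kU$ for all $k\ne0$;
- the half-planes $a^kB^\pm$, for $k\in\mathbb Z$, are pairwise disjoint.

Remove the interiors of $B^\pm$ from $\langle a\rangle\backslash\mathbb H^2$, and glue their boundaries by $b^n$. By the combination theorem, the result is the surface $T=\langle a,b^n\rangle\backslash\mathbb H^2$. On $\partial B^\pm$ we have $f\equiv\beta$ modulo $\ell$, and $\beta$ is $b$-invariant. So $f$ descends to a $1$-Lipschitz map $T\to\mathbb R/\ell\mathbb Z$.

This map vanishes outside the images of $\{r\le r_1\}$ and $U\setminus(B^+\cup B^-)$, which are relatively compact in $T$. By Scott's theorem, a compact neighborhood of these two sets embeds in a finite intermediate cover $S$. Transport $f$ to $S$ and extend it by zero. ∎

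### 6.2 Arithmetic

*Proof of Theorem 1.4.* Let $K$, $L$ and $h$ be as in Section 1.2, and write a bar for the non-trivial automorphism of $L/K$. Choose a totally positive $c\in\mathcal O_K$ such that $-c$ is not a norm from $L$. If $K\neq\mathbb Q$ we can take $c=1$, and if $K=\mathbb Q$ we can take a prime which is inert in $L$.

By Landherr's theorem [Lan35], a Hermitian form over $L/K$ is determined by its rank, its determinant modulo norms, and its signatures at the real places of $K$ which become complex in $L$. Multiplying $h$ by $3c\det h$ makes it positive definite at these places and makes its determinant equal to $3c$ modulo squares. Up to conjugacy and commensurability of the lattice, we may therefore assume
$$h=x\bar x+3w\bar w+cz\bar z .$$

We identify the coordinates $(x,w,z)$ with those of Section 3 by $y=\sqrt3\,w$. This does not change the matrices $[A,\psi]$, and $R$ becomes
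$$(x,w,z)\mapsto\Big(\frac{-x-3w}2,\ \frac{x-w}2,\ z\Big).$$
This map preserves $h$ and the module $\{(x,w,z)\in\mathcal O_L^3: x\equiv w \bmod 2\}$. Let $\Delta$ be the stabilizer of this module in $\mathrm{SU}(h,L)$. It is commensurable with $\mathrm{SU}(h,\mathcal O_L)$ and contains $R$.

Let $\Lambda$ be the group of all $A\in\mathrm{SL}(2,\mathcal O_L)$ which preserve $x\bar x+cz\bar z$ and satisfy $A\equiv1 \bmod 4$. It is torsion-free. The binary form is anisotropic, and it is definite at the other places of $K$. So $\Lambda$ is a cocompact lattice in $\mathrm{SL}(2,\mathbb R)$ [Mor15, Chapter 5]. Moreover $[A,0]\in\Delta$ for all $A\in\Lambda$.

The rank of $\mathcal O_L^\times$ exceeds that of $\mathcal O_K^\times$ by one. So there is a unit $\varepsilon>1$ with $\varepsilon\bar\varepsilon=1$ and $\varepsilon\equiv1\bmod4$. Put $\ell=6\log\varepsilon$. Then
$$a=D(\ell)=\operatorname{diag}(\varepsilon^3,\varepsilon^{-3})\in\Lambda,\qquad [1,\ell]=\varepsilon\cdot\operatorname{diag}(\varepsilon^{-1},\varepsilon^2,\varepsilon^{-1}),$$
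and the second matrix represents an element of $\Delta$.

Take $\Lambda_1$, $S$ and $f$ from Lemma 6.1. A lift of $f$ to $\mathbb H^2$ defines a homomorphism $\varphi\colon\Lambda_1\to\ell\mathbb Z$. Let $V_S$ be the flat bundle over $S$ with holonomy $\gamma\mapsto[\gamma,\varphi(\gamma)]$. By the previous two paragraphs, its projective holonomy lies in $\Delta$.

The simple closed geodesic $\langle a\rangle\backslash\mathcal A$ does not separate $S$, since $f$ has degree one on it. Cutting along it gives a wide surface $Q$ with two boundary circles. The inclusion $\Lambda_1<\mathrm{SL}(2,\mathbb R)$ restricts to a positive lift, because $\operatorname{tr}a>0$. Let $Y$ consist of three copies of $Q$, glued by the identity along both boundary circles, and let $\rho$ be the framed representation of Proposition 5.2.

We check that $\rho$ takes values in $\Delta$, up to conjugation. Over each copy of $Q$, the flat bundle is the restriction of $V_S$. Over $\mathcal A$, the bundle $V_S$ is the product $\mathcal A\times\mathbb R^3$. At the point $ie^t$, the frames for the right and left sides can be taken to be $H(t)$ and $H(t)J$, where $J=\operatorname{diag}(-1,1,1)$. In the product trivialization, the gluing maps (5.2) are therefore
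$$H(t)R^jH(-t)=R^j\qquad\text{and}\qquad H(t)JR^jJH(-t)=R^{-j}.$$
These lie in $\Delta$. So all transition maps of the projectivized bundle lie in $\Delta$, and hence so does its holonomy.

By Proposition 4.3, $\rho$ is undistorted and Zariski dense. It is faithful since $\pi_1(Y)$ is torsion-free. Its image is hyperbolic, whereas $[a,0]$ and $[1,\ell]$ generate a copy of $\mathbb Z^2$ in $\Delta$. So the image has infinite index.

Finally, a lattice commensurable with $\Delta$ contains a finite index subgroup of $\rho(\pi_1(Y))$. This subgroup is the fundamental group of a finite cover of $Y$, which is again a book with all valences three. ∎

*Proof of Corollary 1.5.* In the book $Y$ above, two of the three pages form a closed, locally convex surface. Its fundamental group is quasiconvex and has infinite index in $\pi_1(Y)$. So the subgroup $\Gamma$ given by Theorem 1.4 contains a quasiconvex closed surface group $\Gamma_0$ of infinite index.

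For any infinite index quasiconvex subgroup $\Gamma_0$ of a non-elementary torsion-free hyperbolic group, there is $\gamma\neq1$ such that $\langle\Gamma_0,\gamma\rangle$ is quasiconvex and equals $\Gamma_0*\langle\gamma\rangle$ [Arz01, Theorem 1]. This subgroup is undistorted in $\Gamma$, and hence in $\mathrm{SL}(3,\mathbb R)$. ∎

## 7 An open set of representations

Let $F=\langle s_3,g\mid s_3^2=(s_3gs_3g^{-1})^3=1\rangle$. The presentation of $W$ shows that
$$W=\big(\langle s_1,s_2\rangle\times\langle g\rangle\big)*_{\langle s_1\rangle\times\langle g\rangle}\big(\langle s_1\rangle\times F\big), \tag{7.1}$$
where $\langle s_1,s_2\rangle$ is dihedral of order six. For $\delta>0$ put
$$A_\delta=\begin{pmatrix}\cosh\delta&-\sinh\delta\\ \sinh\delta&-\cosh\delta\end{pmatrix}.$$
A computation gives
$$\operatorname{tr}\big(A_\delta D(\ell)A_\delta D(-\ell)\big)=2-4\sinh^2\delta\,\sinh^2\tfrac\ell2 .$$
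An element of $\mathrm{SL}(2,\mathbb R)$ has order three if and only if its trace is $-1$. So the product above has order three exactly when
$$\sinh\delta\,\sinh\tfrac\ell2=\tfrac{\sqrt3}2. \tag{7.2}$$
Given $\ell>0$, we define $\delta$ by (7.2). Then
$$\rho_\ell(s_1)=\sigma,\qquad \rho_\ell(s_2)=R\sigma,\qquad \rho_\ell(s_3)=[A_\delta,0],\qquad \rho_\ell(g)=H(\ell)$$
defines a representation $\rho_\ell\colon W\to\mathrm{PGL}(3,\mathbb R)$. If $\ell<\frac1{20}$, then $\sinh\delta>34$, and so $\delta>4$.

**Lemma 7.1.** *For $0<\ell<\frac1{20}$, the group $W$ acts admissibly on a tree of pages with three pages at each binding, and $\rho_\ell$ is framed and faithful.*

*Proof.* The matrix $A_\delta$ acts on $\mathbb H^2$ as the reflection in the semicircle $m_0$ with center $\coth\delta$ and radius $1/\sinh\delta$. This geodesic lies to the right of $\mathcal A$, at distance $\delta$. Let $m_k=D(k\ell)m_0$.

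For two circles with radii $r,r'$ and centers at distance $e$, consider the inversive distance $(e^2-r^2-r'^2)/2rr'$. For $m_0$ and $m_k$ it equals
$$2\sinh^2\delta\,\sinh^2\tfrac{k\ell}2-1 .$$
By (7.2), this is $\cos\frac\pi3$ for $k=1$ and is greater than $1$ for $k\ge2$. So the region outside all the semicircles $m_k$ is an infinite convex polygon, with all angles $\frac\pi3$, in which only consecutive sides meet.

By Poincaré's polygon theorem, this polygon is a fundamental domain for the group $F_0$ generated by the reflections in the $m_k$. The only relations in $F_0$ are the Coxeter relations. Hence $s_3\mapsto A_\delta$, $g\mapsto D(\ell)$ identifies $F$ with $F_0\rtimes\langle D(\ell)\rangle$.

Let $\Omega$ be the closed part of the polygon to the right of $\mathcal A$, and put $P=F_0\,\Omega$. This is a convex set bounded by the translates of $\mathcal A$, which are at mutual distances at least $2\delta$. The group $F$ acts cocompactly on $P$, and the stabilizer of $\mathcal A$ is $\langle g\rangle$.

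Extend $\log|\zeta|$ from $\Omega$ to an $F_0$-invariant function $f$ on $P$. It is continuous and $1$-Lipschitz. Since $\delta>4$, the pair $(P,f)$ is a wide page. Let $\varphi\colon W\to\mathbb R$ be the homomorphism with $\varphi(g)=\ell$ and $\varphi(s_i)=0$. Then $f\circ\gamma=f+\varphi(\gamma)$ for $\gamma\in F$.

Let $s_1$ act trivially on $P$, and let $\langle s_1,s_2\rangle$ act trivially on $\mathcal A$. Glue the copies $\gamma P$, for $\gamma\in W$, according to the Bass–Serre tree of (7.1), and set $f(\gamma q)=f(q)+\varphi(\gamma)$. This gives a tree of pages with an admissible action of $W$. The pages along $\mathcal A$ are $P$ and $(s_2s_1)^{\pm1}P$.

For $q\in\partial P$ and $\gamma\in W$, define
$$\Phi(\gamma q,\gamma P)=\rho_\ell(\gamma)[E_q,f(q)].$$
This is well defined, because each $\gamma\in\langle s_1\rangle\times F$ satisfies $\rho_\ell(\gamma)\in[\bar\gamma,\varphi(\gamma)]$. Conditions (1) and (2) of Definition 4.2 hold by construction.

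It suffices to check condition (3) for $q\in\mathcal A$. There $\Phi(q,P)=H(f(q))\langle\sigma\rangle$, and
$$\Phi\big(q,(s_2s_1)^{\pm1}P\big)=R^{\pm1}H(f(q))\langle\sigma\rangle=H(f(q))R^{\pm1}\langle\sigma\rangle .$$
So $\rho_\ell$ is framed.

By Proposition 4.3, its kernel is finite, and hence is conjugate into one of the two factors in (7.1). Since $\rho_\ell$ is injective on both factors, the kernel is trivial. ∎

**Lemma 7.2.** *Every representation of $W$ sufficiently close to $\rho_\ell$ is conjugate to $\rho_{\ell'}$ for some $\ell'$ close to $\ell$.*

*Proof.* Let $\rho$ be close to $\rho_\ell$. Representations of finite groups are locally rigid. After a conjugation close to the identity, we may therefore assume that $\rho(s_1)=\sigma$ and $\rho(s_2)=R\sigma$.

The group $\langle R,\sigma\rangle$ acts absolutely irreducibly on the $xy$-plane and preserves the $z$-axis. Since $\rho(g)$ commutes with this group, it is scalar on both subspaces. Hence $\rho(g)=H(\ell')$ in $\mathrm{PGL}(3,\mathbb R)$, with $\ell'$ close to $\ell$.

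The involution $\rho(s_3)$ commutes with $\sigma$, so it preserves the $y$-axis and the $xz$-plane. Being close to $[A_\delta,0]$, it has the form $[A,0]$, where $A$ is close to $A_\delta$ and has trace $0$ and determinant $-1$.

Conjugation by $H(t)$ fixes the images of $s_1,s_2,g$ and multiplies the off-diagonal entries of $A$ by $e^{\pm t}$. For a suitable small $t$ these entries become opposite, and then $A=A_{\delta'}$ for some $\delta'$. Finally, $\rho(s_3gs_3g^{-1})$ has order three, so $\delta'$ and $\ell'$ satisfy (7.2). ∎

*Proof of Theorem 1.6.* By Lemma 7.1 and Proposition 4.3, the representations $\rho_\ell$ with $0<\ell<\frac1{20}$ are faithful, undistorted and Zariski dense. They are pairwise non-conjugate, as the eigenvalues of $\rho_\ell(g)$ determine $\ell$. Their conjugates form an open set by Lemma 7.2.

The group $W$ is finitely generated and linear, so it is virtually torsion-free. It acts admissibly on a tree of pages with three pages at each binding. It is therefore hyperbolic, and Lemma 2.3 gives the remaining claims. ∎

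## References

[Arz01] G. Arzhantseva, *On quasiconvex subgroups of word hyperbolic groups*, Geom. Dedicata 87 (2001).

[Bar10] T. Barbot, *Three-dimensional Anosov flag manifolds*, Geom. Topol. 14 (2010).

[BH99] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BPS19] J. Bochi, R. Potrie and A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[Bus92] P. Buser, *Geometry and spectra of compact Riemann surfaces*, Birkhäuser, 1992.

[CLP24] L. Carvajales, P. Lessa and R. Potrie, *Quasi-isometric free group representations into $\mathrm{SL}_3(\mathbb R)$*, arXiv:2411.03509.

[CS94] M. Culler and P. Shalen, *Volumes of hyperbolic Haken manifolds, I*, Invent. Math. 118 (1994).

[CT20] R. Canary and K. Tsouvalas, *Topological restrictions on Anosov representations*, J. Topol. 13 (2020).

[DH24] S. Dey and S. Hurtado, *Remarks on discrete subgroups with full limit sets in higher rank Lie groups*, arXiv:2405.10209.

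[DT23] S. Douba and K. Tsouvalas, *On regular subgroups of $\mathrm{SL}_3(\mathbb R)$*, arXiv:2306.11262.

[Gol09] W. Goldman, *Trace coordinates on Fricke spaces of some simple hyperbolic surfaces*, in Handbook of Teichmüller theory, Vol. II, EMS, 2009.

[GW12] O. Guichard and A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[Lab06] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[Laf07] J.-F. Lafont, *Diagram rigidity for geometric amalgams of free groups*, J. Pure Appl. Algebra 209 (2007).

[Lan35] W. Landherr, *Äquivalenz Hermitescher Formen über einem beliebigen algebraischen Zahlkörper*, Abh. Math. Sem. Univ. Hamburg 11 (1935).

[LLS] G.-S. Lee, J. Lee and F. Stecker, *Anosov triangle reflection groups in $\mathrm{SL}(3,\mathbb R)$*, arXiv:2106.11349.

[LR16] D. Long and A. Reid, *Thin surface subgroups in cocompact lattices in $\mathrm{SL}(3,\mathbb R)$*, Illinois J. Math. 60 (2016).

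[LRT11] D. Long, A. Reid and M. Thistlethwaite, *Zariski dense surface subgroups in $\mathrm{SL}(3,\mathbb Z)$*, Geom. Topol. 15 (2011).

[Mor15] D. W. Morris, *Introduction to arithmetic groups*, Deductive Press, 2015.

[NS12] H. Namazi and J. Souto, *Non-realizability and ending laminations: proof of the density conjecture*, Acta Math. 209 (2012).

[Ohs11] K. Ohshika, *Realising end invariants by limits of minimally parabolic, geometrically finite groups*, Geom. Topol. 15 (2011).

[Sco78] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. (2) 17 (1978); correction, ibid. 32 (1985).

[Tso24] K. Tsouvalas, *Robust quasi-isometric embeddings inapproximable by Anosov representations*, arXiv:2402.09339.

[Tso26] K. Tsouvalas, *Robust quasi-isometric embeddings of virtually free groups*, arXiv:2603.25098.
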